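# The entanglement wedge metric from entanglement entropy

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that in AdS₃/CFT₂ the entanglement entropies of short intervals near a boundary point determine the metric of a time-symmetric slice in a bulk neighborhood of that point. The metric is assumed smooth up to the conformal boundary, but no symmetry, analyticity, field equation or sign of curvature is required. The proof combines the angular momentum of geodesics in Riemann normal coordinates with a Carleman estimate whose weight is a function on kinematic space. Together with a recent theorem of Stefanov, it fixes the metric throughout the entanglement wedge of any interval whose subintervals show no phase transition. This region is optimal. In a static bulk, slightly boosted intervals also fix the lapse.

---

A region $A$ of a quantum system with reduced density matrix $\rho_A$ has entanglement entropy $S_A=-\mathrm{Tr}\,\rho_A\ln\rho_A$. In AdS₃/CFT₂ [1], on a time-symmetric slice and at leading order in $G_N$, the Ryu–Takayanagi (RT) formula [2] gives

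$$S_A=\frac{\mathrm{Length}(\gamma_A)}{4G_N},\tag{1}$$

where $\gamma_A$ is the shortest bulk curve homologous to $A$. If spacetime is built from entanglement [3], this relation should determine the metric.

Wang, Wu and Yang [4] observed that the metric of a maximally symmetric space in Riemann normal coordinates (RNC) contains the same function as the vacuum and thermal entropies of a CFT₂. They asked whether local geometry can also be recovered in less trivial asymptotically AdS spaces. Inversion formulas exist for homogeneous states [5, 6], and kinematic space describes a bulk point by the geodesics through it [7]. The general uniqueness argument of [8] needs at least four bulk dimensions.

For an inhomogeneous slice of AdS₃, Graham, Guillarmou, Stefanov and Uhlmann [9] recovered the Taylor series of the metric at the boundary, which settles the analytic case. Lefeuvre [10] proved uniqueness from all renormalized geodesic lengths when both metrics have negative curvature. Humbert and Muñoz-Thon [11] proved it for simple metrics, those with no trapped geodesics and no conjugate points even at infinity, within one conformal class. Both results need data on the whole boundary. Negative curvature is also a physical restriction, since the Hamiltonian constraint $K=-1+8\pi G_N\mathcal E$ violates it wherever the energy density $\mathcal E$ is large.

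For compact surfaces, Pestov and Uhlmann [12] solved the simple case. Stefanov [13] has now proved local and partial-data rigidity, and Paternain has independently treated the linearized problem [14]. These theorems start from exact data on a boundary at finite distance. The Taylor series supplies such data on a cutoff curve $z=\epsilon$ only up to errors $O(\epsilon^\infty)$. The local problem in two dimensions is not elliptic, so these errors cannot simply be dropped. In this paper we prove the missing theorem at infinity.

We set $R_{AdS}=1$. By a *bulk* we mean the interior $M$ of a compact, connected, oriented surface, of any topology and with any number of boundary circles. It carries a smooth metric that near the boundary has the Fefferman–Graham (FG) form

$$g=\frac{dz^2+h(z,x)^2dx^2}{z^2},\qquad h(0,x)=1,\tag{2}$$

with $h$ smooth up to $z=0$. Here $x$ is arclength in the CFT. For an interval with ends $a,b$ and cutoff $z=\epsilon$, we write $4G_NS=L(a,b)-2\ln\epsilon+o(1)$. Primes refer to a second bulk. Our main result is the following.

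**(A)** *If $L=L'$ for all sufficiently short intervals near a boundary point $x_0$, then $h=h'$ in a neighborhood of $(0,x_0)$.*

Combining it with [13] gives the global statement.

**(B)** *Let $A$ be an open subset of the boundary, and let $\mathcal U$ be an open family of intervals with ends in $A$. Assume that $\mathcal U$ contains all sufficiently short intervals near each point of $A$, and that each member can be shrunk to a point of $A$ within $\mathcal U$. If $L=L'$ on $\mathcal U$ and this function is smooth there, then the regions of $M$ and $M'$ swept out by the RT curves of $\mathcal U$ are isometric. Near $A$ the isometry is the identity in FG coordinates.*

Smoothness of $L$ expresses the absence of a phase transition. It is a property of the entropy alone, and no further condition is placed on the interior of either bulk.

Let us begin on the geometry side. Write a unit vector as $v=z\cos\theta\,\partial_z+zh^{-1}\sin\theta\,\partial_x$, with momentum $\xi=g(v,\partial_x)=h\sin\theta/z$, and let $X$ generate the geodesic flow. We use the following facts from [9, §§2, 4, 5].

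- A geodesic starting at small $z$ with $\dot z\le0$ obeys $z(t)\le Cz(0)e^{-t}$.
- In the variables $(z,x,\xi)$, the field $X/z$ is smooth up to $z=0$ and transverse to it. The limiting values of $(x,\xi)$, which we call *end data*, label geodesics smoothly and uniquely.
- If $M$ is a negatively curved disc, any two points of the closed disc are joined by a unique geodesic. The polar angle about an interior point extends smoothly to the boundary without critical points, and $B_p(b)=\lim_{q\to b}[d(p,q)+\ln z(q)]$ is smooth.

In such a disc, for a geodesic running from $a$ or $p$ to $b$, the first variation of length gives

$$\partial_aL=-\xi_a,\qquad \partial_bL=\xi_b,\qquad \partial_bB_p=\xi_b .\tag{3}$$

To prove (A) we may assume that both bulks are such discs. Put $x_0=0$. On the upper half-plane, replace $h$ by $1+\chi_0(z/\delta,x/\delta)(h-1)$, where $\chi_0$ is a cutoff equal to one near the origin. The curvature of (2) is

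$$K=-1+\frac{z\,\partial_zh-z^2\partial_z^2h}{h},\tag{4}$$

so for small $\delta$ the new metric has $-4\le K\le-\tfrac14$. It is hyperbolic outside a bounded set and so defines a bulk that is a disc. We fix $\delta$.

The lengths $L$ of short intervals near $x_0$ are unchanged. Indeed, they tend to $-\infty$ with the size of the interval, while curves leaving a fixed neighborhood of $x_0$ have renormalized length bounded below. For an open interval $I$, let $W(I)$ be the open region between $I$ and its geodesic. It is convex, and every geodesic through it has at least one end in $I$.

We call a function of unit vectors *tempered* if each of its derivatives in $(z,x,\theta)$ is $O(z^{-j})$ for some $j$. We call it *flat* if each derivative is $O(z^j)$ for every $j$.

The end data are tempered. To see this, note that $K$ and its covariant derivatives are bounded, so the $j$-th derivatives of the flow, measured with $g$, grow at most like $e^{C_j|t|}$. After a time $O(\ln 1/z)$, a geodesic is heading for the boundary within $\pi/4$ of the normal, at a small height $\epsilon\ge z^C$. From there on, with $z=\epsilon\lambda$ and $\xi=\zeta/\epsilon$, it obeys

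$$\frac{dx}{d\lambda}=-\frac{\epsilon\lambda\zeta}{h\sqrt{h^2-\lambda^2\zeta^2}},\qquad \frac{d\zeta}{d\lambda}=-\frac{\epsilon\lambda\zeta^2\,\partial_xh}{h^2\sqrt{h^2-\lambda^2\zeta^2}} .\tag{5}$$

These equations are regular for $0\le\lambda\le1$, uniformly down to $\epsilon=0$, which proves the claim.

Next we expand functions of unit vectors in angular modes, $u=\sum_ku_k$ with $u_k\propto e^{ik\theta}$. Then $X=X_++X_-$, where $X_\pm$ shifts the mode by $\pm1$. With respect to the Liouville measure [15],

$$X_\pm^\dagger=-X_\mp,\qquad [X_-,X_+]u_k=\tfrac k2Ku_k .\tag{6}$$

For a function $f$ on $M$ we have $X_+f=\partial f(v)$, $X_-f=\bar\partial f(v)$ and $X_\mp X_\pm f=\tfrac14\Delta f$.

A *first integral* is a solution of $X\psi=0$, that is, a function on kinematic space. If $\psi$ is real and even under $v\to-v$, define $\widehat\psi=\psi_0+2\sum_{k>0}\psi_k$. The relations $X_+\psi_{k-1}+X_-\psi_{k+1}=0$ give the Pestov–Uhlmann formula [12]

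$$\mathrm{Re}\,\widehat\psi=\psi,\qquad X\widehat\psi=X_-\psi_0-X_+\psi_0 .\tag{7}$$

If $\psi$ is bounded and tempered, then $\widehat\psi$ is tempered. Its imaginary part is the Hilbert transform of $\psi$ in $\theta$, which is bounded by $C\ln(1/\epsilon)\sup|\psi|+C\epsilon\sup|\partial_\theta\psi|$ for every small $\epsilon$. Taking $\epsilon$ to be a power of $z$ gives $\mathrm{Im}\,\widehat\psi=O(\ln1/z)$. Hence $e^{c\widehat\psi}$ is tempered for every complex $c$.

We can now see what RNC contribute in a general geometry. They produce a first integral that marks a bulk point.

**(C)** *For each point $p$ there are smooth real first integrals $\Lambda$, odd, and $\vartheta$, even, such that $\Lambda$ vanishes exactly on the geodesics through $p$, and $F=\Lambda e^{i\vartheta}$ is tempered and has no modes below $-1$.*

In polar RNC about $p$, the metric is $g=dr^2+J(r,\varphi)^2d\varphi^2$. The angular momentum $\ell=J^2\dot\varphi=g(v,\partial_\varphi)$ has only modes $\pm1$, and it vanishes exactly on the geodesics through $p$. The equation of motion for $\varphi$ reads

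$$X\ell=\omega(v)\,\ell,\qquad \omega=(\partial_\varphi\ln J)\,d\varphi .\tag{8}$$

The one-form $\omega$ is smooth on the closed disc. Near $p$, the function $j=J/r$ is smooth in Cartesian normal coordinates $y$, and the Jacobi equation gives

$$j(y)=1-r^2\int_0^1\lambda(1-\lambda)(Kj)(\lambda y)\,d\lambda .$$

Thus $\omega$ is a smooth multiple of the smooth form $r^2d\varphi$. Near the boundary, $zJ=1/|d\varphi|_{z^2g}$ is smooth and positive. The field $\partial_\varphi$ is smooth and tangent to the boundary, because geodesics meet the boundary orthogonally. So $\partial_\varphi\ln J$ is smooth there too.

Solve the Dirichlet problem $-2i\partial\bar\partial f_2=d\omega$ with $f_2=0$ on the boundary. Then

$$\omega=df_1+i(\partial f_2-\bar\partial f_2),\tag{9}$$

with $f_1,f_2$ real and smooth on the closed disc.

We now use a theorem of Eptaminitakis and Grebnev [16, Theorem 4], in the following special case. *On a simple asymptotically hyperbolic surface, every function that is smooth up to the boundary and vanishes there is the angular average of a smooth first integral. As a function of the end data, this first integral is conormal and decaying as $|\xi|\to\infty$; in particular it is bounded with all its derivatives.*

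Negatively curved discs are simple. Taking the real and even part, we obtain a bounded tempered first integral $\vartheta$ with $\vartheta_0=f_2$. Put

$$F=\ell\,e^{-f_1+i\widehat\vartheta},\qquad \Lambda=\ell\,e^{-f_1-\mathrm{Im}\,\widehat\vartheta}.\tag{10}$$

Equations (7)–(9) give $XF=0$, and hence $X\Lambda=0$. The exponential in $F$ is tempered and has only even nonnegative modes. This proves (C). The exponential is a holomorphic integrating factor in the sense of [17].

The central step is a unique continuation property from infinity.

**(D)** *For every open interval $I\ni x_0$ there is a neighborhood $V$ of $x_0$ with the following property. Let $n\ge1$, and let $u$ be a smooth function of unit vectors over $W(I)$, flat near each point of $I$. If $u$ has only modes $k\le-n$ and $Xu$ has no modes $k<-n$, then $u=0$ over $V$.*

We first construct a weight. It will be a bounded, tempered, even first integral $\psi\ge0$, supported on geodesics with both ends in an interval $I_1\Subset I$, and satisfying

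$$\Delta\psi_0\ge0\ \text{ everywhere},\qquad \Delta\psi_0>0\ \text{ near }x_0 .\tag{11}$$

Fix a small $s_1>0$. Let $m(s)=e^{-1/(s_1-s)}$ for $s<s_1$ and $m(s)=0$ otherwise. Let $\mu\ge0$ be a smooth nonzero bump function supported in $|c|\le s_1/4$. For a geodesic $\gamma$ define

$$\psi^c(\gamma)=\int_0^{s_1}m(s)\,\mathbf 1\{\text{both ends of }\gamma\text{ lie in }(c-s,c+s)\}\,ds,\qquad \psi=\int\mu(c)\,\psi^c\,dc .\tag{12}$$

If $\gamma$ has ends $a<b$, then $\psi$ is the integral of a smooth density over $\{c-s<a,\ c+s>b\}$. It is therefore a smooth function of $(a,b)$ with bounded derivatives, and so it is tempered. It remains to check (11), which we do for each $c$.

Let $\gamma_s$ be the geodesic with ends $c\pm s$, and let $\alpha_s(q)$ be the angle that $(c-s,c+s)$ subtends at $q$. We have $\partial_s\alpha_s>0$, and $\alpha_s=\pi$ exactly on $\gamma_s$. Define $\sigma(q)$ by $q\in\gamma_{\sigma(q)}$. The fraction of directions at $q$ whose geodesic has both ends in the interval is $\max(\alpha_s-\pi,0)/\pi$. So $\psi^c_0=0$ where $\sigma\ge s_1$, and elsewhere

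$$\pi\psi_0^c=\int_\sigma^{s_1}m(s)(\alpha_s-\pi)\,ds,\qquad \pi\Delta\psi^c_0=m(\sigma)\,|\nabla\sigma|\,|\nabla\alpha_s|_{s=\sigma}+\int_\sigma^{s_1}m(s)\,\Delta\alpha_s\,ds .\tag{13}$$

Here we used $\nabla\alpha_s=-(\partial_s\alpha_s)\nabla\sigma$ at $s=\sigma$. We need three bounds.

First, let $\nu$ be the unit field pointing away from one end of $\gamma_s$, and let $\nu^\perp$ be its rotation by $\pi/2$. Then $\nabla_\nu\nu=0$, $\nabla_{\nu^\perp}\nu=\kappa\nu^\perp$ and $\mathrm{div}\,\nu^\perp=0$. Curvature comparison gives $\kappa\ge\frac12$. Labelling the two ends by $\pm$, we have, up to an overall sign,

$$\nabla\alpha_s=\kappa_+\nu_+^\perp-\kappa_-\nu_-^\perp,\qquad \Delta\alpha_s=\nu_+^\perp\kappa_+-\nu_-^\perp\kappa_- .\tag{14}$$

On $\gamma_s$ the two fields are opposite, so $|\nabla\alpha_s|=\kappa_++\kappa_-\ge1$ there.

Second, differentiate the Riccati equation $\nu\kappa+\kappa^2+K=0$, using $[\nu,\nu^\perp]=-\kappa\nu^\perp$. This gives

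$$(\nu+3\kappa)(\nu^\perp\kappa)=-\nu^\perp K .\tag{15}$$

By (4), $|dK|_g\le Cz$. At distance $t$ from $q$ along the ray toward the source of $\nu$, we have $z\le z(q)e^t$. Integrating (15) therefore gives

$$|\nu^\perp\kappa|\le Cz(q)\int_0^\infty e^{-3t/2}e^t\,dt=2Cz(q).$$

To justify the absence of a boundary term, first place the two sources at finite points of $\gamma_s$. There $\nu^\perp\kappa$ tends to zero at the source, and the bound is uniform. As the sources move to the ends, the angles converge locally uniformly, so the bound on the Laplacian persists. Thus $|\Delta\alpha_s|\le4Cz$ where $\sigma<s$.

Third, $y=1/|\nabla\sigma|$ is the normal Jacobi field of the family $\gamma_s$. It obeys $\ddot y+Ky=0$, and $zy\to1$ at both ends. The Hessian of $1/z$ is $g/z+O(1)$, and $K=-1+O(z)$. Hence $Y=1/z+C_1$ satisfies $\ddot Y+KY<0$ along geodesics when $C_1$ is large and $z$ is small. It follows that $y/Y$ has no positive interior maximum. So $y\le Y\le2/z$ when $s_1$ is small, which means $|\nabla\sigma|\ge z/2$.

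Since $m$ is decreasing, (13) now gives

$$\pi\Delta\psi_0^c\ge m(\sigma)\,z\left(\tfrac12-4Cs_1\right).$$

For small $s_1$ this is positive wherever $\sigma<s_1$. Averaging over $c$ proves (11).

We turn to the proof of (D). Choose a smooth cutoff $\chi$ on the closed disc, supported in $W(I)\cup I$ and equal to one near the closure of $W(I_1)$. Let $\Pi$ project onto the modes $k\le-n$. For $\tau>0$ put

$$w=\Pi\big(e^{\tau\widehat\psi}\chi u\big),\qquad D=e^{\tau\widehat\psi}Xe^{-\tau\widehat\psi}=D_++D_-,\qquad D_\pm=X_\pm\pm\tau\,(X_\pm\psi_0),\tag{16}$$

where the form of $D_\pm$ follows from (7). The function $w$ is flat, so all integrations by parts and sums below converge.

We have $D_\pm^\dagger=-D_\mp$. By (6), $[D_-,D_+]=\frac12(kK+\tau\Delta\psi_0)$ on mode $k$. Therefore

$$\|D_-w_k\|^2=\|D_+w_k\|^2+\tfrac12\int(kK+\tau\Delta\psi_0)\,|w_k|^2 .\tag{17}$$

Near the support of $d\chi$, the weight $\psi$ vanishes in every direction. There $\widehat\psi=0$, $w=\chi u$ and $D=X$. Consequently

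$$D\big(e^{\tau\widehat\psi}\chi u\big)=e^{\tau\widehat\psi}\chi\,Xu+R,\qquad R=u\,X\chi .$$

The first term on the right has no modes below $-n$. Hence

$$D_+w_{k-2}=R_{k-1}-D_-w_k\qquad(k\le-n).\tag{18}$$

Take the squared norm of (18), insert (17), and sum over $k\le-n$. The terms $\|D_+w_k\|^2$ telescope. Dropping the two that remain, which are nonnegative, we find

$$\tfrac12\sum_{k\le-n}\int(kK+\tau\Delta\psi_0)\,|w_k|^2\le2\sum_{k\le-n}\big|\big(X_-(\chi u)_k,\,R_{k-1}\big)\big| .\tag{19}$$

The right side does not depend on $\tau$. On the left, $kK\ge0$.

Finally, $e^{-\tau\widehat\psi}$ has only nonnegative modes, so $\chi u=\Pi(e^{-\tau\widehat\psi}w)$. Its modulus is $e^{-\tau\psi}\le1$. On each circle of directions, the $L^2$ norm of $\chi u$ is therefore at most that of $w$. Thus (19) gives

$$\int\Delta\psi_0\,|\chi u|^2\le\frac{\mathrm{const}}{\tau}.\tag{20}$$

Letting $\tau\to\infty$ and using (11) proves (D), with $V$ independent of $u$.

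For a single mode, this argument is Carleman's estimate with a subharmonic weight [18]. Twisting an energy identity by a connection of favorable curvature goes back to [19]. Here the weight also vanishes on every geodesic for which we lack data, and this is what localizes the estimate.

We now bring in the entropies and prove (A). Suppose $L=L'$ on all subintervals of a short interval $I\ni x_0$.

The difference $h'-h$ is flat along $I$; this is the boundary determination of [9, 20]. Otherwise, let $c(x)z^j$ be its lowest nonzero Taylor term. After exchanging the metrics if necessary, $c>0$ near some point. There $g'\ge g$, strictly on vectors with $\dot x\ne0$. A short $g'$-geodesic is then strictly shorter when measured with $g$, so $L<L'$, a contradiction.

Every $g'$-geodesic through $W'(I)$ has an end in $I$. Define its *partner* to be the $g$-geodesic with the same end data at that end and the same orientation. If both ends lie in $I$, then (3) shows that the two choices agree: both give the $g$-geodesic with the same endpoints. Evaluating on partners turns the functions $\Lambda,\vartheta,F$ of (C) into smooth first integrals $\Lambda',\vartheta',F'$ of $g'$ over $W'(I)$, with the same parities.

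Identify the unit vectors of the two metrics through $\theta$. We claim that $F'-F$ is flat near each point of $I$. The coefficients of $X'-X$ are flat and $F$ is tempered, so $X'F=(X'-X)F$ is flat. Along an outgoing $g'$-geodesic, $F$ tends to its value on the partner. Hence, for $\dot z\le0$,

$$F'-F=\int_0^\infty(X'F)\circ\phi'_t\,dt,\tag{21}$$

where $\phi'_t$ is the flow of $X'$. This integral is flat, because $z(t)\le Cz(0)e^{-t}$ and each derivative of the flow grows at most exponentially. For $\dot z\ge0$ we integrate backward instead.

Let $u$ be the part of $F'$ with modes $k\le-2$. It is flat, because $F$ has no such modes. Since $X'F'=0$, the function $X'u$ has no modes below $-2$. Applying (D) to $g'$ gives $u=0$ over a neighborhood $V$ of $x_0$ that does not depend on $p$.

On the circle of directions at any $q\in V$, the function

$$F'e^{-i\widehat{\vartheta'}}=\Lambda'\,e^{\mathrm{Im}\,\widehat{\vartheta'}}\tag{22}$$

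therefore has no modes below $-1$. It is also real and odd, so it is a multiple of $\cos(\theta-\theta_0)$ for some $\theta_0$. Thus *at each $q\in V$, either $\Lambda'$ has exactly two zeros or it vanishes in all directions.*

Choose $I_2\ni x_0$ so short that $W'(I_2)\subset V$, and let $p\in W(I_2)$. Take two distinct $g$-geodesics through $p$ with all ends in $I_2$. Their ends interlace, so the $g'$-geodesics with the same ends cross at a point $q\in W'(I_2)$. At $q$ the function $\Lambda'$ has four zeros, so it vanishes in all directions. Hence the partner of *every* $g'$-geodesic through $q$ passes through $p$.

From this incidence property we pass to distances by the first variation, following the same order of argument as [13]; see also [21]. By (3), $\partial_bB'_q=\partial_bB_p$ for all $b\in I$. If $a,b$ are the ends of one of our two geodesics, then

$$B_p(a)+B_p(b)=L(a,b)=L'(a,b)=B'_q(a)+B'_q(b).$$

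So the constant of integration is zero, and $B'_q=B_p$ on $I$.

Now take $b=x(p)$. The ray from $p$ to $b$ is the vertical line, so $\xi_b=0$ and $B_p(b)=\ln z(p)$. The $g'$-ray from $q$ to $b$ then also has $\xi_b=0$, so it is the same vertical line, and $\ln z(q)=\ln z(p)$. Hence $q=p$ in FG coordinates.

We have shown that $B'_p(b)=B_p(b)$ for all $p\in W(I_2)$ and $b\in I$. As a function of $p$, this distance has unit gradient in both metrics. For any $b$ whose ray is not vertical, this gives

$$h^2=\frac{z^2(\partial_xB)^2}{1-z^2(\partial_zB)^2}=h'^2 .\tag{23}$$

This completes the proof of (A).

We turn to (B) and return to the unmodified bulks. The first task is to show that smoothness of $L$ controls the RT curves.

An RT curve consists of one geodesic from $a$ to $b$ and possibly some closed geodesics. Bending its two ends near the boundary gives competitors for nearby intervals. Their length is a smooth function that touches $L$ from above, with gradient $(-\xi_a,\xi_b)$. So the first two relations in (3) hold on $\mathcal U$. The open component is therefore the unique geodesic with end data $(a,-\partial_aL)$, and it depends smoothly on $(a,b)$.

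The total length of the closed components is then continuous. It vanishes for short intervals, and it cannot lie strictly between zero and the length of the shortest closed geodesic. It therefore vanishes on all of $\mathcal U$.

The map $(a,b)\mapsto(a,\xi_a)$ has a smooth left inverse, obtained by following the geodesic to its other end. So $\partial_a\partial_bL\neq0$, and the RT curves form an open family of geodesics. By (3), corresponding RT curves of the two bulks have the same data at both ends.

We use Stefanov's theorems [13, Theorems 6 and 7] in the following form. *Let two smooth, compact, connected surfaces with strictly convex boundary share an open boundary portion, with the same induced metric. Let $\mathcal C$ be an open family of geodesic chords of the first surface with ends in that portion. Assume that $\mathcal C$ contains all sufficiently short chords near each point of the portion, and that each member can be shrunk within $\mathcal C$ to such a point. If the chords of the second surface with the same entry data have the same exit data, then the unions of the two families are isometric by a map fixing the portion. Also, an $L^1$ function whose integrals over $\mathcal C$ vanish is zero almost everywhere on the union of $\mathcal C$.*

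Fix an open set $A_1\Subset A$. By (A) and compactness, for small $\epsilon$ the two metrics coincide in $z<2\epsilon$ over a fixed neighborhood of $\overline{A_1}$. The surfaces obtained by removing $z<\epsilon$ are compact, with strictly convex boundary.

Let $\mathcal C$ consist of those chords, cut out by RT curves of $\mathcal U$, that end over $A_1$ and can be shrunk to a point through such chords. For small $\epsilon$ it contains the required short chords. The two tails of each RT curve lie in the common collar and are fixed by the end data. So the entry and exit data agree, and the theorem gives an isometry. It maps each chord to the corresponding chord and preserves arclength.

Any given RT curve of $\mathcal U$ contributes to $\mathcal C$ once $A_1$ is large enough and $\epsilon$ is small enough, because its deformation to a short interval is a compact path in $\mathcal U$. The isometries for different $A_1$ and $\epsilon$ agree where they overlap, since each preserves renormalized arclength along RT curves. Together they give the isometry claimed in (B).

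Two cases of (B) deserve mention. Suppose first that $\mathcal U$ consists of all compact subintervals of an open interval $A$. As a subinterval shrinks, its RT curve sweeps out its homology region, and these regions are nested [22]. So *if the entropy is smooth on the subintervals of $A$, it determines the metric on the entanglement wedge of $A$.*

Suppose next that the boundary is a single circle. An interval with a short complement shares its RT curve with that complement, so the wedges exhaust $M$. Thus *an entropy that is smooth for all intervals determines the whole bulk.* In particular, every simple asymptotically hyperbolic surface is determined by its renormalized boundary distance. For such surfaces this removes the curvature assumption of [10] and the conformal assumption of [11].

The region in (B) cannot be enlarged. Multiply $g$ by a factor that is at least one, and that differs from one only on a compact set disjoint from the swept region. The RT curves of $\mathcal U$ keep their lengths and no competitor becomes shorter. So $L$ is unchanged on $\mathcal U$.

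So far we have recovered the spatial metric. Suppose now that the spacetime is static,

$$ds^2=-N^2dt^2+g,$$

with $zN$ smooth and positive up to the boundary. Shift one end of the interval by a small time $T$. Following [23], let $L(a,b,T)$ be the renormalized length of the spacelike geodesic that continues the RT curve.

A geodesic with Killing energy $E=N^2\dot t$ projects to a geodesic of $(1+E^2N^{-2})g$. Since $\partial_a\partial_bL\ne0$, the one with ends $a,b$ exists and is smooth in $E$ for small $E$. We have $T=E\int_\gamma N^{-2}ds+O(E^3)$ and $\partial_TL=-E$. Hence

$$\partial_T^2L\big|_{T=0}=-\Big(\int_\gamma N^{-2}\,ds\Big)^{-1}.\tag{24}$$

Suppose two static spacetimes satisfy the hypotheses of (B) and also agree in (24) on $\mathcal U$. After identifying the swept regions, the bounded function $f=N^{-2}-N'^{-2}$ integrates to zero on every RT curve of $\mathcal U$. It is flat along $A$, since a lowest nonzero Taylor term would give a short geodesic with nonzero integral.

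Take a short interval $I\subset A$. Over $W(I)$, define $u=-\int_0^\infty f\,dt$ if the forward end lies in $I$, and $u=\int_{-\infty}^0f\,dt$ if the backward end does. The two definitions agree when both apply. The function $u$ is real and odd, it is flat by the argument for (21), and $Xu=f$.

Applying (D) with $n=1$ to the negative modes of $u$ shows that $u$, and hence $f$, vanishes near each point of $A$. The second part of Stefanov's theorem, applied to $f$ extended by zero, then gives $N=N'$ on the whole swept region. The full three-dimensional metric is therefore determined there.

Let us return to the two examples of [4], taking a boundary circle of length $2\pi$. The vacuum has

$$L=2\ln\Big(2\sin\frac l2\Big),$$

which is smooth for every interval length $0<l<2\pi$. By (B), the only bulk with this boundary circle and these entropies is the hyperbolic plane, $h=1-z^2/4$.

In the black hole phase at inverse temperature $\beta$,

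$$L=2\ln\Big(\frac\beta\pi\sinh\frac{\pi l}\beta\Big)$$

holds up to the transition length $l_c$. Any bulk with these entropies has the BTZ metric $h=1+\pi^2z^2/\beta^2$ down to the area radius $(2\pi/\beta)\coth(\pi l_c/\beta)$. Below that radius the metric can be changed without affecting them. In both examples the symmetry of the geometry is a conclusion rather than an assumption.

How does this answer the question of [4]? The entropy does determine the local geometry in general, and with it the RNC coefficient $J(r,\varphi)$. The link between the two is the angular momentum $J^2\dot\varphi$. Its zero set is the family of geodesics through a point, and (D) shows that the entropies near the boundary fix which families these are.

Our results are uniqueness theorems, and we do not obtain a closed formula for $h$ or a stability estimate. We have assumed that $h$ is smooth in $z$, which excludes the fractional powers and logarithms produced by some matter fields. We have not treated branches of the entropy that cannot be joined smoothly to short intervals, or general time-dependent spacetimes. In the time-dependent case the extremal curves need not lie on a common surface, and a replacement for the angular mode expansion would be needed.
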